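\documentclass{elsarticle}

\usepackage{hyperref}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\def\ri{\mathrm i}
\def\e{\mathrm e}
\def\C{\mathbb C}
\def\R{\mathbb R}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\begin{frontmatter}

\title{Nonlinear Instability of the Peregrine Breather: Onset and Saturation for Every Localized Perturbation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Peregrine breather of the focusing nonlinear Schr\"odinger equation is nonlinearly and orbitally unstable under \emph{every} nonzero smooth perturbation that decays faster than exponentially. On a background of amplitude $a$, a perturbation of size $\delta$ reaches order one at time $(1+o(1))\log(1/\delta)/(2a^2)$, and the solution never returns to the Peregrine family. At later times its intensity converges weakly to an explicit self-similar profile, which is independent of the perturbation and vanishes at the center. The same profile is reached from the Stokes wave, from the Akhmediev and Kuznetsov-Ma breathers, and from rogue waves of any order. For this limit we assume no smallness, and nothing about eigenvalues or spectral singularities. The proof applies the maximum principle to the growth rates of the Zakharov-Shabat eigenfunctions.
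\end{abstract}

\begin{keyword}
Rogue wave\sep Peregrine solution\sep Nonlinear instability\sep Long-time asymptotics
\end{keyword}

\end{frontmatter}

\section{Introduction}

The standard model of a rogue wave is the Peregrine breather \cite{Peregrine},
\begin{equation}\label{Peregrine}
u_P(x,t)=a\e^{2\ri a^2t}\left(-1+\frac{4+16\ri a^2t}{1+4a^2x^2+16a^4t^2}\right),\qquad a>0,
\end{equation}
which solves the focusing nonlinear Schr\"odinger (NLS) equation
\begin{equation}\label{nls}
\ri u_t+u_{xx}+2|u|^2u=0 .
\end{equation}
It describes a single peak that emerges from the Stokes wave $a\e^{2\ri a^2t}$ and sinks back into it. This background is subject to modulational instability (MI). In the linear approximation a Fourier mode of wave number $|\mu|<2a$ grows at the rate $|\mu|\sqrt{4a^2-\mu^2}$, whose maximum is $\sigma_{\max}=2a^2$. Using the scaling $u\mapsto au(ax,a^2t)$, we set $a=1$ from now on.

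Stability questions for \eqref{nls} can be approached through the Zakharov-Shabat (Z-S) system \cite{ZS},
\begin{equation}\label{zs}
\begin{aligned}
\Phi_x&=X\Phi, & X&=\begin{pmatrix}-\ri\lambda&\ri u\\ \ri u^*&\ri\lambda\end{pmatrix},\\
\Phi_t&=V\Phi, & V&=\begin{pmatrix}-2\ri\lambda^2+\ri|u|^2&2\ri\lambda u-u_x\\ 2\ri\lambda u^*+u_x^*&2\ri\lambda^2-\ri|u|^2\end{pmatrix},
\end{aligned}
\end{equation}
which is compatible exactly when $u$ solves \eqref{nls}. Calini, Schober and Strawn \cite{CSS} used its squared eigenfunctions to show that $u_P$ is linearly unstable, with growth rates up to $\sigma_{\max}$. Their simulations, like those of \cite{KH}, indicate that the instability persists in the full equation. Bilman and Miller \cite{BiM} solved the linearized Cauchy problem at $u_P$ for localized data. Linear instabilities of other breathers are studied in \cite{GS,HP}.

Less has been proved at the nonlinear level. Mu\~noz \cite{Munoz} (see also \cite{AFM}) deduced the orbital instability of $u_P$ in Sobolev spaces from its convergence to the Stokes wave. This shows that some perturbations are amplified, but it does not determine the fate of a given one. The effect of perturbations on the spectral data is examined in \cite{KPR,GK}. For periodic waves of many dispersive models, suitably chosen perturbations of size $\delta$ are known to escape in a time of order $\log(1/\delta)$ \cite{JLL}.

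The nonlinear stage of MI is best understood for the Stokes wave itself. Whitham theory predicts a modulated elliptic wave in the wedge $|x|<4\sqrt2\,t$ \cite{EGKK,Kam}. Biondini and Mantzavinos \cite{BM} proved this by nonlinear steepest descent, for exponentially decaying perturbations with no eigenvalues or spectral singularities. Their analysis has been extended to include a soliton \cite{BLM} and the edges of the wedge \cite{ZGW}. Perturbations of $u_P$ lie outside this theory, since they approach the background only algebraically and $u_P$ itself corresponds to a spectral singularity. Bilman and Miller \cite[Section~1]{BiM} ask which localized perturbations of a rogue wave excite instabilities, and how these instabilities saturate.

In this work we answer both questions for smooth perturbations $\delta w$ that decay faster than any exponential. \emph{Every} $w\neq0$ excites the instability. For small $\delta$, the solution leaves the Peregrine family at time
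\begin{equation}\label{Tdelta}
(1+o(1))\,T_\delta,\qquad T_\delta=\frac{\log(1/\delta)}{\sigma_{\max}}=\frac12\log\frac1\delta ,
\end{equation}
and does not come back (Theorem~\ref{thmP}). The saturated state does not depend on $w$. For perturbations of any size,
\[
\frac1t\int_0^{\xi t}|u(x,t)|^2\,dx\longrightarrow F(\xi)\qquad(t\to\infty),
\]
where $F$ is explicit and $F(\xi)\sim4\xi/\log(1/\xi)$ as $\xi\downarrow0$ (Theorem~\ref{thmF}). Thus the mean intensity drops from $1$ to $0$ at the center of the wedge. This limit holds for every breather obtained from the Stokes wave by B\"acklund transformations, with no spectral hypothesis.

We borrow the phase function of \cite{BM}, and the idea of \cite{BiM} of working with an entire fundamental matrix inside a large disc of the $\lambda$-plane. Reading a weak limit from exponential growth rates goes back to Lax and Levermore \cite{LL}. In place of steepest descent we use a maximum principle for subharmonic functions. This principle ignores isolated points, so eigenvalues and spectral singularities need no separate analysis.

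Section~\ref{eig} constructs the eigenfunctions of a perturbed breather and shows that the perturbation always produces reflection. Section~\ref{growth} gives a priori bounds. Section~\ref{phase} defines $F$ and describes the limiting phase. The two theorems are proved in Section~\ref{main} and compared with earlier results in Section~\ref{comp}.

\section{Constructing the Eigenfunctions of a Perturbed Breather}
\label{eig}

We use the gauge form of the B\"acklund transformation \cite{SZ,CSS}. Let $\Phi\neq0$ solve \eqref{zs} at $(u,\nu)$ with $\im\nu>0$, and let $\Pi=\Phi\Phi^\dagger/|\Phi|^2$. Then $\tilde u=u-2(\nu-\nu^*)\Pi_{12}$ solves \eqref{nls}, and the gauge matrix $(\lambda-\nu^*)I-(\nu-\nu^*)\Pi$ maps solutions of \eqref{zs} at $(u,\lambda)$ to solutions at $(\tilde u,\lambda)$.

By a \emph{breather} $u_B$ we mean the result of $N\ge0$ successive transformations of $\e^{2\ri t}$ at points $\nu_1,\dots,\nu_N$, not necessarily distinct. The choice
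\[
\nu=\ri,\qquad \Phi=\left(\e^{\ri t}(1+2x+4\ri t),\ -\ri\e^{-\ri t}(1-2x-4\ri t)\right)^T
\]
gives $u_P$. Other choices give the Akhmediev and Kuznetsov-Ma breathers, and repetition at $\nu=\ri$ gives the higher-order rogue waves \cite{BiM}.

Since $\|\Pi\|=1$ and $\Pi_x=(I-\Pi)X\Pi+\Pi X^\dagger(I-\Pi)$, with $X$ evaluated at $\nu$, induction and \eqref{nls} show that $u_B$ and all its derivatives are bounded on $\R^2$. Let $G(x,\lambda)$ be the product of the $N$ gauge matrices at $t=0$. It is a monic polynomial of degree $N$ in $\lambda$ with coefficients bounded in $x$, and $\det G=\prod_j(\lambda-\nu_j)(\lambda-\nu_j^*)$.

We call $w\in C^\infty(\R)$ \emph{localized} if $w$ and each of its derivatives are $O(\e^{-n|x|})$ for every $n$. Examples are test functions and finite sums of Gaussians. Throughout, $u_B$ and a localized $w\neq0$ are fixed, and $u=u^\delta$ solves \eqref{nls} with
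\begin{equation}\label{data}
u^\delta(x,0)=u_B(x,0)+\delta w(x),\qquad 0\le\delta\le1 .
\end{equation}
The size of $w$ is arbitrary. Constants may depend on $u_B$ and $w$, but not on $\delta$ unless this is stated.

We parametrize the curve $k^2=\lambda^2+1$ by $z\in\C\setminus\{0\}$:
\[
\lambda=\tfrac12(z^{-1}-z),\qquad k=\tfrac12(z^{-1}+z),\qquad z=k-\lambda .
\]
The map $z\mapsto\hat z=-1/z$ fixes $\lambda$ and reverses $k$. For $u=1$ the equation $\Phi_x=X\Phi$ has the solutions $e_\pm(z)\e^{\pm\ri kx}$, where
\[
e_+=(z,1)^T,\quad e_-=(1,-z)^T,\qquad e_\pm(\hat z)=\mp z^{-1}e_\mp(z).
\]
On the sets $E_R=\{\im\lambda\ge0,\ |\lambda|\ge R\}$, $R>1$, we always take $k=\lambda+O(1/\lambda)$. Then $\im k\ge0$ and $z=O(1/\lambda)$.

In the rest of this section $t=0$. Let $Y(x,y)$ and $Y_0(x,y)$ be the transfer matrices of $\Phi_x=X\Phi$ from $y$ to $x$ for the potentials $u$ and $u_B$. The off-diagonal part of $X$ is skew-Hermitian, so both have norm at most $\e^{|\im\lambda||x-y|}$. Write $X=X_0+\delta W$, with $W=\ri\left(\begin{smallmatrix}0&w\\w^*&0\end{smallmatrix}\right)$, and set
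\[
K_\pm(x,\lambda)=-\int_x^{\pm\infty}Y(x,y)W(y)Y_0(y,x)\,dy,\qquad J_\pm=I+\delta K_\pm .
\]
Because $w$ is localized, $K_\pm$ are entire in $\lambda$ and jointly continuous in $(x,\lambda,\delta)$. They satisfy
\begin{equation}\label{Kode}
\partial_xK_\pm=W+XK_\pm-K_\pm X_0 .
\end{equation}
Moreover $J_\pm=\lim_{y\to\pm\infty}Y(x,y)Y_0(y,x)$, so $\det J_\pm=1$, and $J_\pm$ is unitary for real $\lambda$. The Jost solutions of $\Phi_x=X\Phi$,
\[
\psi_\pm(x,z)=J_\pm(x,\lambda)\,G(x,\lambda)\,e_\pm(z)\,\e^{\pm\ri kx},
\]
are holomorphic on all of $\C\setminus\{0\}$.

\begin{lemma}\label{jost}
There are $R_0>1$ and $C$ such that $|\lambda^{-N}K_\pm Ge_\pm|\le C/|\lambda|$ for all $x\in\R$, $\lambda\in E_{R_0}$ and $\delta\in[0,1]$.
\end{lemma}

\begin{proof}
We treat the upper sign, the other being symmetric. By continuity we may assume $\delta>0$. The matrix $\Lambda=\lambda^{-N}G\,(e_-,e_+)$ equals $I+O(1/\lambda)$ uniformly in $x$. Write $\lambda^{-N}\psi_+=\Lambda\mu\,\e^{\ri kx}$. Then $\mu\to(0,1)^T$ as $x\to+\infty$, and
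\[
\mu_1(x)=-\delta\int_x^\infty\e^{2\ri k(y-x)}(\tilde W\mu)_1\,dy,\qquad
\mu_2(x)=1-\delta\int_x^\infty(\tilde W\mu)_2\,dy,
\]
where $\tilde W=\Lambda^{-1}W\Lambda=W+O(|w|/|\lambda|)$. Since $\im k\ge0$, Gronwall's inequality gives $|\mu|\le C$, and hence $|\partial_x\mu_2|\le C|w|$. Integrating the term $\ri w\mu_2$ by parts in the first equation gives $\mu_1=O(\delta/\lambda)$. The second equation then gives $\mu_2-1=O(\delta/\lambda)$. Finally, $\delta\lambda^{-N}K_+Ge_+=\Lambda(\mu-(0,1)^T)$.
\end{proof}

Over each $\lambda$ there are four Jost solutions, and we need their Wronskians. Evaluate all matrices at $x=0$, and write
\[
S=J_-^{-1}J_+=I+\delta\Sigma,\qquad \Sigma=J_-^{-1}(K_+-K_-).
\]
Then
\begin{equation}\label{wr}
\begin{aligned}
\det(\psi_\pm(\hat z),\psi_\pm(z))&=-2k\det G,\\
\det(\psi_-(z),\psi_+(z))&=\mathcal A(z), &\mathcal A&=\det(Ge_-,SGe_+),\\
\det(\psi_-(\hat z),\psi_+(z))&=\delta\,\mathcal B(z), &\mathcal B&=z^{-1}\det(Ge_+,\Sigma Ge_+).
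\end{aligned}
\end{equation}
The functions $\mathcal A$ and $\mathcal B$ are holomorphic in $z\ne0$ and jointly continuous in $(z,\delta)$. Lemma~\ref{jost} gives $\lambda^{-2N}\mathcal A\to1$ at infinity in $E_{R_0}$, so $\mathcal A\not\equiv0$. The function $\mathcal B$ measures reflection. The next result is the reason why no perturbation is exceptional.

\begin{proposition}\label{rigid}
For every $\delta\in[0,1]$, the function $\mathcal B$ is not identically zero.
\end{proposition}

\begin{proof}
We first record three identities:
\begin{gather}
\det(Ge_-,\Sigma Ge_+)=\det(K_-Ge_-,J_+Ge_+)+\det(Ge_-,K_+Ge_+),\label{id1}\\
\Sigma+\Sigma^\dagger+\delta\Sigma^\dagger\Sigma=0\quad(\lambda\in\R),\qquad \tr\Sigma+\delta\det\Sigma=0 .\label{id2}
\end{gather}
For $\delta>0$ they follow from $\mathcal A=\det(J_-Ge_-,J_+Ge_+)$, from the unitarity of $S$, and from $\det S=1$. They extend to $\delta=0$ by continuity.

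Suppose $\mathcal B\equiv0$. Then $\Sigma Ge_+=\beta(z)Ge_+$ with $\beta$ meromorphic, and replacing $z$ by $\hat z$ gives $\Sigma Ge_-=\beta(\hat z)Ge_-$. Since $|\beta|\le\|\Sigma\|$, the function $\beta$ is holomorphic on $\C\setminus\{0\}$. By \eqref{id1} and Lemma~\ref{jost}, $\beta(z)\to0$ as $z\to0$ with $\im\lambda\ge0$. By \eqref{id2} and analytic continuation,
\[
\beta(z^*)^*=\beta(\hat z)=-\frac{\beta(z)}{1+\delta\beta(z)} .
\]
Hence $\beta\to0$ as $z\to0$ and as $z\to\infty$, in all directions. Liouville's theorem gives $\beta\equiv0$, so $\Sigma\equiv0$.

Thus $K_+=K_-$ at $x=0$, and by \eqref{Kode} at every $x$. Call this matrix $K$. The two estimates of Lemma~\ref{jost} now combine to give $K=O(1/\lambda)$ in $E_{R_0}$. Unitarity of $J_+$ on the real axis gives, as above,
\[
K(\lambda^*)^\dagger=-K(\lambda)\left(I+\delta K(\lambda)\right)^{-1},
\]
so $K$ decays in the lower half-plane as well. Being entire, $K$ vanishes for every $x$. Then \eqref{Kode} gives $w=0$, a contradiction.
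\end{proof}

\section{A Priori Bounds via the Maximum Principle}
\label{growth}

By the usual contraction argument, $v=u-u_B$ exists on a maximal interval $[0,t_*)$ and is continuous there with values in every $H^j(\R)$. If $t_*<\infty$, then $\|v\|_{H^1}$ is unbounded. Local conservation of mass allows us to define $M$ by
\[
M_x=|u|^2,\qquad M_t=-2\im(u^*u_x),\qquad M(0,0)=0 .
\]

Fix $x,y\in\R$ and $t\in[0,t_*)$, and let $U(\lambda)$ be the transfer matrix of \eqref{zs} from $(y,0)$ to $(x,t)$. It is entire of order at most two, has determinant one, and is unitary for real $\lambda$. On $E_{R_0}$, normalize the vectors $\psi_\pm(y,z)$ to
\[
\chi_+=(m_+,1)^T,\qquad\chi_-=(1,m_-)^T .
\]
By Lemma~\ref{jost}, after enlarging $R_0$, we have $|m_\pm|\le C/|\lambda|\le1/2$ uniformly in $y$ and $\delta$. Set
\[
\varphi_\pm=\e^{\mp\ri\theta}U\chi_\pm,\qquad\theta=\lambda(x-y)+2\lambda^2t .
\]
Unitarity gives, with $C$ independent of $x,y,t$,
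\begin{equation}\label{realbd}
\log|\varphi_\pm|\le C\lambda^{-2}\qquad\text{on }E_{R_0}\cap\R .
\end{equation}

\begin{lemma}\label{mass}
For fixed $x,y,t,\delta$, the functions $\varphi_\pm$ are bounded on $E_{R_0}$, and
\[
\lim_{\kappa\to+\infty}2\kappa\log|\varphi_\pm(\ri\kappa)|=\pm\left(M(x,t)-M(y,0)\right).
\]
\end{lemma}

\begin{proof}
In this proof constants may depend on $x,y,t,\delta$. Let $\im\lambda\ge\kappa_0$ with $\kappa_0$ large, and let $\Psi$ solve \eqref{zs} with $\Psi(y,0)=\chi_+$. At time zero $\Psi$ decays at $+\infty$. It does so at all times in $[0,t]$, because $V$ is bounded on $\R\times[0,t]$.

At each such time, the right side of
\[
m(x')=-\ri\int_{x'}^\infty\e^{2\ri\lambda(r-x')}\left(u-u^*m^2\right)(r)\,dr
\]
is a contraction of the unit ball of $C_b(\R)$, with constant at most $1/2$. Its fixed point solves $m_x=-2\ri\lambda m+\ri u-\ri u^*m^2$. Hence $(m,1)^T\exp\int(\ri\lambda+\ri u^*m)$ solves $\Phi_x=X\Phi$ and decays at $+\infty$. Two decaying solutions have zero Wronskian, so $\Psi_1/\Psi_2=m$.

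The function $u/(2\lambda)+\ri u_x/(4\lambda^2)$ satisfies the same Riccati equation up to $O(|\lambda|^{-2})$, and therefore the integral equation up to $O(|\lambda|^{-2}/\im\lambda)$. It follows that
\[
m=\frac u{2\lambda}+\frac{\ri u_x}{4\lambda^2}+O\left(\frac1{|\lambda|^2\im\lambda}\right).
\]
Substitution in the second row of \eqref{zs} gives
\begin{align*}
\partial_x\log\Psi_2&=\ri\lambda+\frac{\ri M_x}{2\lambda}+O(|\lambda|^{-2}),\\
\partial_t\log\Psi_2&=2\ri\lambda^2+\frac{\ri M_t}{2\lambda}+O\left(\frac1{|\lambda|\im\lambda}\right).
\end{align*}
Integrating from $(y,0)$ to $(x,t)$ gives the stated limit for $\varphi_+$, and shows that $\varphi_+$ is bounded for $\im\lambda\ge\kappa_0$. It is bounded on the real axis by \eqref{realbd}. In the two half-strips in between it grows at most like $\exp(C|\lambda|^2)$, so it is bounded there by the Phragm\'en-Lindel\"of theorem.

For $\varphi_-$ one argues at $-\infty$. There $\Psi_2/\Psi_1=-u^*/(2\lambda)+\ri u_x^*/(4\lambda^2)+\cdots$, and the first row of \eqref{zs} gives the same formulas for $\log\Psi_1$ with opposite signs.
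\end{proof}

We use two standard facts about subharmonic functions \cite[Chapter~3]{Ransford}. Here $\C^+$ is the open upper half-plane.
\begin{enumerate}
\item[(S1)] Let $f$ be subharmonic and bounded above on a domain in $\C^+$. If $\limsup f\le0$ at all but countably many boundary points, then $f\le0$.
\item[(S2)] Let $g_n$ be subharmonic and locally uniformly bounded above on a domain. Then the upper semicontinuous regularization of $\limsup g_n$ is subharmonic or identically $-\infty$. If it is nonpositive, then $\limsup_n\max_Qg_n\le0$ for every compact subset $Q$.
\end{enumerate}
The harmonic measure of the semicircle $|\lambda|=R$ in $E_R$ is
\[
\omega_R(\lambda)=\frac2\pi\arg\frac{\lambda-R}{\lambda+R}.
\]
It satisfies $\omega_R\le\frac4\pi\arctan\frac12<\frac23$ on $|\lambda|=2R$, and $\kappa\,\omega_R(\ri\kappa)\to4R/\pi$ as $\kappa\to\infty$.

Let $f$ be continuous and bounded above on $E_R$, and subharmonic in its interior. Suppose $f\le L$ on the semicircle and $f\le\varepsilon\lambda^{-2}$ on $E_R\cap\R$, where $L,\varepsilon\ge0$. Then (S1) gives
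\begin{equation}\label{ext}
f\le(L+\varepsilon)\,\omega_R+\varepsilon\re\lambda^{-2}\qquad\text{in }E_R\cap\C^+ .
\end{equation}

\begin{proposition}\label{apriori}
Let $\Theta=1+|x-y|+t$ and $R\ge R_0$. With constants independent of $x,y,t,\delta$,
\begin{gather}
\log\|U(\lambda)\|\le C_R\,\Theta\im\lambda\qquad(|\lambda|\le R,\ \im\lambda\ge0),\label{Ubd}\\
|M(x,t)-M(y,0)|\le C\,\Theta .\label{Mbd}
\end{gather}
Moreover $t_*=\infty$.
\end{proposition}

\begin{proof}
Let $f=\max_\pm\log|\varphi_\pm|$, and let $L$ be the maximum of $\max(f,0)$ on the semicircle $|\lambda|=R$. By Lemma~\ref{mass}, \eqref{realbd} and \eqref{ext}, we have $f\le\frac23L+C$ on the semicircle $|\lambda|=2R$. Since $|\det(\chi_-,\chi_+)|\ge3/4$, on that semicircle
\[
\log\|U\|\le f+|\theta|+C\le\tfrac23L+C_R\Theta .
\]
The function $\log\|U\|$ is subharmonic and vanishes on $\R$, so the last bound holds in the whole half-disc of radius $2R$. On $|\lambda|=R$ we have $f\le\log\|U\|+|\theta|+C$. Therefore $L\le\frac23L+C_R\Theta$, that is, $L\le3C_R\Theta$.

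In the half-disc of radius $2R$, the harmonic measure of the semicircle is $O(\im\lambda)$ for $|\lambda|\le R$. This proves \eqref{Ubd}. For \eqref{Mbd}, put $\lambda=\ri\kappa$ in \eqref{ext}, multiply by $2\kappa$, and use Lemma~\ref{mass}.

Suppose $t_*<\infty$. By \eqref{Mbd}, $\int_y^{y+1}|v|^2dx$ is bounded uniformly in $y$ and $t<t_*$. Summing the Sobolev inequality over unit intervals gives $\|v\|_{L^4}^4\le C\|v\|_{L^2}\|v\|_{H^1}$. The equation for $v$ is Hamiltonian, with the time-dependent energy
\[
\mathcal E=\int\left(|v_x|^2-|u_B+v|^4+|u_B|^4+4|u_B|^2\re(u_B^*v)\right)dx .
\]
Hence the time derivatives of $\mathcal E$ and of $\|v\|_{L^2}^2$ are $O(\|v\|_{L^2}^2+\|v\|_{L^4}^4)$, and so $O(\|v\|_{H^1}^2)$. For large $C'$ we also have $\mathcal E+C'\|v\|_{L^2}^2\ge\frac12\|v\|_{H^1}^2$. Gronwall's inequality then bounds $\|v\|_{H^1}$ on $[0,t_*)$, a contradiction.
\end{proof}

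Global existence for non-decaying data has recently been established in much greater generality \cite{Ath,KWXZ}, and \cite{Ath} also works with a potential for the mass. What we need below is the bound \eqref{Ubd}.

\section{The Limiting Phase and the Mass Profile}
\label{phase}

For $\xi>0$ we choose $p,s>0$ and $q\ge0$ with
\begin{equation}\label{psq}
p+s=\xi/4,\qquad q^2=1-2ps .
\end{equation}
If $\xi\ge4\sqrt2$, we take $q=0$. If $\xi<4\sqrt2$, then $q>0$ automatically, and we require
\begin{equation}\label{period}
\re\int_0^1(s+\ri\tau)\sqrt{\frac{(p+\ri\tau)^2+q^2}{1-\tau^2}}\;d\tau=0,
\end{equation}
with the principal square root. These are the modulation equations of \cite{EGKK,Kam,BM}, written for the branch point $\alpha=-p+\ri q$.

The left side of \eqref{period} is continuous in $p\in[0,\xi/4]$. It equals $\xi/4$ at $p=0$. It is negative at $p=\xi/4$, where $s=0$ and the root has positive imaginary part. So a solution $p\in(0,\xi/4)$ exists. We fix one for now, and obtain its uniqueness in the proof of Theorem~\ref{thmF}. Define
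\begin{equation}\label{F}
F(\xi)=8p\,(1+s^2-ps)=\xi+4q^2(p-s),
\end{equation}
and extend $F$ to an odd function on $\R$. Note that $F(\xi)=\xi$ for $|\xi|\ge4\sqrt2$.

\begin{lemma}\label{small}
As $\xi\downarrow0$, we have $F(\xi)\sim4\xi/\log(1/\xi)$.
\end{lemma}

\begin{proof}
The root in \eqref{period} is $r=\sqrt{1+\zeta}$, where $\zeta=p(2\ri\tau+p-2s)/(1-\tau^2)$. Since $\re r\ge0$, we have $|r-1|\le\min(|\zeta|,|\zeta|^{1/2})$. Also $r-1-\zeta/2=-(r-1)^2/2$. Replacing $r$ by $1$ on $[1-p,1]$ and by $1+\zeta/2$ on $[0,1-p]$ therefore changes the integral by $O(p)$. Thus
\[
0=s+\frac p2\int_0^{1-p}\frac{s(p-2s)-2\tau^2}{1-\tau^2}\,d\tau+O(p)=s-(1+o(1))\,\frac p2\log\frac1p .
\]
Hence $\xi\sim2p\log(1/p)$, and $F\sim8p\sim4\xi/\log(1/\xi)$.
\end{proof}

Following \cite{BM}, we introduce a phase $\Omega$ with
\begin{equation}\label{dOmega}
\Omega'(\lambda)=4(\lambda+s)\sqrt{\frac{(\lambda+p)^2+q^2}{\lambda^2+1}},
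\end{equation}
where the root tends to $1$ at infinity. For $q=0$ we take $\Omega=k(2\lambda+\xi)$, cut along $[-\ri,\ri]$. For $q>0$ we cut $\C^+$ along the segment $[\alpha,\ri]$ and take $\Omega=\int_0^\lambda\Omega'$. Expanding \eqref{dOmega} and using \eqref{psq} gives, near infinity, a Laurent series with real coefficients,
\begin{equation}\label{Omega}
\Omega=2\lambda^2+\xi\lambda+c+\frac{F(\xi)}{2\lambda}+O(\lambda^{-2}).
\end{equation}
Let $H=\im\Omega$, $h=|H|$ and $\Gamma=\{\lambda\in\C^+:h(\lambda)=0\}$.

\begin{lemma}\label{tree}
The function $h$ is single-valued and continuous on $\C^+\cup\R$. It vanishes on $\R$ and is harmonic on $\C^+\setminus\Gamma$. Near each point of $\Gamma\setminus\{\ri,\alpha\}$ it has the form $|\tilde h|$, with $\tilde h$ harmonic and $\nabla\tilde h\neq0$.

The set $\Gamma$ is the union of a simple curve $\Gamma_1$ from a real point to infinity and an arc $\Gamma_2$ starting at $\ri$. If $\xi<4\sqrt2$, then $\Gamma_2$ meets $\Gamma_1$ only at its endpoint $\alpha$. If $\xi\ge4\sqrt2$, then $\Gamma_2$ ends on $\R$ and does not meet $\Gamma_1$ in $\C^+$.
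\end{lemma}

\begin{proof}
For $q=0$, the function $H$ vanishes on $\R$ and at $\ri$, and it only changes sign across the cut. We check the same for $q>0$. The period of $\Omega'$ around the cut is real, as one sees by deforming the contour to the boundary of a large half-disc. So $H$ is single-valued and vanishes on $\R$. Condition \eqref{period} says that $H(\ri)=0$. The two boundary values of $\Omega'$ on the cut are opposite, so those of $H$ have constant sum, equal to $2H(\ri)=0$. In particular $H(\alpha)=0$. In both cases $\Omega'$ has no zeros in $\C^+\setminus\{\ri,\alpha\}$, and the first paragraph of the lemma follows.

Thus $\Gamma$ is a smooth curve away from $\ri$ and $\alpha$. Its ends are determined by the local behavior of $\Omega$:
\begin{itemize}
\item one arc leaves $\ri$, where the exponent of $\Omega$ is $1/2$;
\item three arcs leave $\alpha$ when $q>0$, since the exponent there is $3/2$;
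\item one arc goes to infinity, by \eqref{Omega};
\item $j$ arcs enter $\C^+$ at a real zero of $\Omega'$ of order $j$, and none enter at other real points.
\end{itemize}
By the maximum principle $\C^+\setminus\Gamma$ has no bounded component. Hence $\Gamma\cup\R$ contains no bounded closed curve.

If $q>0$, the only real zero of $\Omega'$ is $-s$. No arc returns to $\alpha$, so the three arcs from $\alpha$ end at $\ri$, $-s$ and $\infty$. If $q=0$, the real zeros are $-p$ and $-s$, counted with multiplicity. The two arcs leaving them cannot join, so one ends at $\ri$ and the other at $\infty$.
\end{proof}

For $\xi<0$ we take the function $h$ belonging to $|\xi|$ and compose it with $\lambda\mapsto-\lambda^*$. Near infinity we replace $\Omega(\lambda)$ by $\Omega(-\lambda)$. Then \eqref{Omega} and the reflected form of Lemma~\ref{tree} hold.

The curve $\Gamma_1$ divides $\C^+$ in two, and $\Gamma_2$ is a slit in one of the parts. So $\C^+\setminus\Gamma$ has two simply connected components $D_\pm$, which we label so that $\pm H>0$ in $D_\pm$ near infinity. Let $k_\pm$ be the branch of $k$ on $D_\pm$ that is asymptotic to $\lambda$, and define
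\[
\ell(\lambda)=\psi_\pm(0,k_\pm-\lambda),\qquad\lambda\in D_\pm .
\]

A small disc about a point of $\Gamma\setminus\{\ri,\alpha\}$ is cut in two by $\Gamma$. The values of $\ell$ on the two halves extend to holomorphic vectors $\ell'$ and $\ell''$ on the disc. On the two sides of $\Gamma_2$ the branches of $k$ are opposite, because one passes from one side to the other by circling $\ri$ once. By \eqref{wr}, up to sign,
\begin{equation}\label{edge}
\det(\ell',\ell'')=\begin{cases}2k\det G&\text{on }\Gamma_2,\\ \mathcal A&\text{on }\Gamma_1\text{ where }k_+=k_-,\\ \delta\,\mathcal B&\text{on }\Gamma_1\text{ where }k_+=-k_- .\end{cases}
\end{equation}
If $|\xi|\ge4\sqrt2$, the last case does not occur. Indeed, $k_+=k_-$ near infinity, and this persists along $\Gamma_1$ by continuity.

\section{Nonlinear Instability: General Breathers and the Peregrine Breather}
\label{main}

Both theorems rest on the following estimate. It says that the eigenfunction with initial value $\ell$ decays along the ray $x=\xi t$ at least at the rate $h$.

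\begin{proposition}\label{key}
Let $\xi\neq0$, $t_n\to\infty$ and $\delta_n\in(0,1]$. If $|\xi|<4\sqrt2$, assume that $\log(1/\delta_n)=o(t_n)$. Let $\ell_n$ and $M_n$ correspond to $u^{\delta_n}$, and let $U_n$ be its transfer matrix from $(0,0)$ to $(\xi t_n,t_n)$. Then
\begin{gather}
\limsup_{n\to\infty}\,t_n^{-1}\log|U_n\ell_n|\le-h\qquad\text{on }D_+\cup D_-,\label{decay}\\
t_n^{-1}M_n(\xi t_n,t_n)\longrightarrow F(\xi).\label{Mlim}
\end{gather}
\end{proposition}

\begin{proof}
It suffices to treat subsequences along which $\delta_n\to\delta_*\in[0,1]$. Define
\[
f_n=\max\left\{t_n^{-1}\log|U_n\ell_n|+h,\ \ t_n^{-1}\log\|U_n\|-h\right\}\quad\text{on }D_+\cup D_-,
\]
and $f_n=t_n^{-1}\log\|U_n\|$ on $\Gamma$. The vectors $\ell_n$ are uniformly bounded on bounded sets. So \eqref{Ubd} gives, for each $\rho$,
\begin{equation}\label{fn}
f_n\le C_\rho\im\lambda+h+o(1)\qquad\text{uniformly for }|\lambda|\le\rho .
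\end{equation}
Let $f$ be the upper semicontinuous regularization of $\limsup f_n$ on $\C^+$. We show that $f\le0$.

\emph{Step 1: crossing $\Gamma$.} Each $f_n$ is subharmonic on $D_\pm$, and by (S2) so is $f$. Let $Z$ consist of $\ri$, $\alpha$, and the points of $\Gamma$ over which $\det G$, $\mathcal A$ or $\mathcal B$ vanishes for $\delta=\delta_*$. By Proposition~\ref{rigid}, $Z$ has finitely many points in each bounded set.

Take a small disc about a point of $\Gamma\setminus Z$. By \eqref{edge} and the assumption on $\delta_n$, we have $|\det(\ell_n',\ell_n'')|\ge\e^{-o(t_n)}$ on the disc. Cramer's rule then gives, uniformly on the disc,
\begin{equation}\label{cramer}
t_n^{-1}\log\|U_n\|=t_n^{-1}\log\max\left(|U_n\ell_n'|,|U_n\ell_n''|\right)+o(1).
\end{equation}
Write $h=|\tilde h|$, with $\tilde h>0$ on the half where $\ell_n=\ell_n'$. Insert \eqref{cramer} in the definition of $f_n$ on that half. Of the three resulting terms, $t_n^{-1}\log|U_n\ell_n'|-\tilde h$ is dominated by $t_n^{-1}\log|U_n\ell_n'|+\tilde h$ and can be dropped. Hence
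\begin{equation}\label{cross}
f_n=\max\left\{t_n^{-1}\log|U_n\ell_n'|+\tilde h,\ \ t_n^{-1}\log|U_n\ell_n''|-\tilde h\right\}+o(1).
\end{equation}
The same formula holds on the other half by symmetry, and on $\Gamma$ by \eqref{cramer}. The maximum in \eqref{cross} is subharmonic on the whole disc. By (S2), $f$ is therefore subharmonic on $\C^+\setminus Z$.

\emph{Step 2: behavior at infinity.} Choose $R\ge R_0$ so large that the series \eqref{Omega} converges on $E_R$, and that the sets $D_\pm\cap E_R$ are connected and given by $\pm H>0$. On $E_R$ put
\begin{align*}
g_n&=\max_\pm\left\{t_n^{-1}\log|U_n\chi_\pm|\pm H\right\}\\
&=\max_\pm\left\{t_n^{-1}\log|\varphi_\pm|\pm\im(\Omega-2\lambda^2-\xi\lambda)\right\},
\end{align*}
where $\chi_\pm$ and $\varphi_\pm$ are taken with $y=0$, $(x,t)=(\xi t_n,t_n)$ and $\delta=\delta_n$. On $D_\pm\cap E_R$, the vector $\ell_n$ is $\chi_\pm$ times a scalar of modulus comparable to $|\lambda|^N$. Since $|\det(\chi_-,\chi_+)|\ge3/4$, the argument for \eqref{cross} shows that $f_n-g_n\to0$ uniformly on bounded subsets of $E_R\cap\C^+$.

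Each $g_n$ is subharmonic in the interior of $E_R$, and it is bounded above by Lemma~\ref{mass} and \eqref{Omega}. On the real axis $g_n\le Ct_n^{-1}\lambda^{-2}$, by \eqref{realbd}. For $\rho\ge R$, let $L_n(\rho)$ be the maximum of $\max(g_n,0)$ on the semicircle $|\lambda|=\rho$. Then \eqref{ext} gives
\begin{equation}\label{gn}
g_n\le\left(L_n(\rho)+Ct_n^{-1}\right)\omega_\rho+Ct_n^{-1}\re\lambda^{-2}\qquad\text{in }E_\rho\cap\C^+ .
\end{equation}
By \eqref{fn} the sequence $L_n(R)$ is bounded, so $f$ is bounded above on $\C^+$. Also by \eqref{fn}, $\limsup f\le0$ at every real point. Now (S1) gives $f\le0$ on $\C^+\setminus Z$, which proves \eqref{decay}.

\emph{Step 3: the mass.} In the interior of $E_R$, the function $f$ is the regularization of $\limsup g_n$. It is therefore subharmonic there, and so nonpositive at the points of $Z$ as well. Let $\varepsilon>0$. By (S2), $g_n\le o(1)$ uniformly on the arc $\{|\lambda|=2R,\ \im\lambda\ge\varepsilon\}$. On the rest of that semicircle, \eqref{fn} gives $g_n\le C\varepsilon+o(1)$. Hence $L_n(2R)\to0$.

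Take $\rho=2R$ and $\lambda=\ri\kappa$ in \eqref{gn}, multiply by $2\kappa$, and let $\kappa\to\infty$ with $n$ fixed. Lemma~\ref{mass} and \eqref{Omega} give
\[
\left|t_n^{-1}M_n(\xi t_n,t_n)-F(\xi)\right|\le\frac{16R}\pi\left(L_n(2R)+Ct_n^{-1}\right),
\]
and the right side tends to zero.
\end{proof}

\subsection*{General breathers: the saturated state}

\begin{theorem}\label{thmF}
Let $u_B$ be any breather and let $w\neq0$ be localized. The solution with data \eqref{data} exists for all $t\ge0$, and for all real $\xi_1<\xi_2$,
\begin{equation}\label{law}
\lim_{t\to\infty}\frac1t\int_{\xi_1t}^{\xi_2t}|u^\delta(x,t)|^2\,dx=F(\xi_2)-F(\xi_1).
\end{equation}
Here $F$ is uniquely determined by \eqref{psq}--\eqref{F}. The limit holds for each fixed $\delta\in(0,1]$, and also when $\delta\in(0,1]$ varies with $t$ in such a way that $\log(1/\delta)=o(t)$. In particular,
\begin{equation}\label{vacuum}
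\lim_{t\to\infty}\frac1{2\xi t}\int_{-\xi t}^{\xi t}|u^\delta|^2\,dx=\frac{4+o(1)}{\log(1/\xi)}\qquad\text{as }\xi\downarrow0,
\end{equation}
and $\inf_x|u^\delta(x,t)|\to0$ as $t\to\infty$.
\end{theorem}

\begin{proof}
Global existence is part of Proposition~\ref{apriori}. For $\xi\neq0$, \eqref{Mlim} gives $M(\xi t,t)/t\to F(\xi)$. This extends to $\xi=0$, because $M$ is nondecreasing in $x$ and $F(\xi)\to0$ as $\xi\to0$. This proves \eqref{law}, and Lemma~\ref{small} gives the last two claims.

Proposition~\ref{key} applies to any solution $p$ of \eqref{period}, so all solutions give the same value of $F(\xi)$. For fixed $c=\xi/4<\sqrt2$ and $s=c-p$,
\[
\partial_p\left[8p(1+s^2-ps)\right]=8(1+c^2-6cp+6p^2)\ge8-4c^2>0 .
\]
Hence $p$ is unique.
\end{proof}

\subsection*{The Peregrine breather: onset and escape}

Now let $u_B=u_P$. We measure the distance to the whole Peregrine family
\[
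\mathcal P=\left\{\e^{\ri\gamma}u_P(\cdot-x_0,t_0):\gamma,x_0,t_0\in\R\right\},\qquad
d_\delta(t)=\inf_{P\in\mathcal P}\|u^\delta(\cdot,t)-P\|_{L^\infty}.
\]
The phase and both translations may thus be readjusted at every instant.

\begin{theorem}\label{thmP}
Let $u_B=u_P$, let $w\neq0$ be localized, and let $T_\delta=\frac12\log(1/\delta)$.
\begin{enumerate}
\item[(i)] For $0<\eta<1$,
\[
\lim_{\delta\to0}\ \sup_{0\le t\le(1-\eta)T_\delta}\|u^\delta(\cdot,t)-u_P(\cdot,t)\|_{H^1}=0 .
\]
\item[(ii)] For $\eta>0$,
\[
\liminf_{\delta\to0}\ \inf_{t\ge(1+\eta)T_\delta}d_\delta(t)\ge\frac{\eta}{14(1+\eta)} .
\]
\item[(iii)] For each $\delta\in(0,1]$, with an absolute constant $c_0>0$,
\[
\liminf_{t\to\infty}d_\delta(t)\ge1,\qquad
\liminf_{t\to\infty}\ t^{-1/2}\inf_{P\in\mathcal P}\|u^\delta(\cdot,t)-P\|_{L^2}\ge c_0 .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
(i) The difference $v=u^\delta-u_P$ satisfies
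\[
\ri v_t+v_{xx}+4|u_P|^2v+2u_P^2v^*=-4u_P|v|^2-2u_P^*v^2-2|v|^2v .
\]
By \eqref{Peregrine}, both $\|u_P\|_{L^\infty}-1$ and $\|\partial_xu_P\|_{L^\infty}$ are $O(1/(1+t))$. The real potential $4|u_P|^2$ enters the $H^1$ estimate only through its derivative. So, as long as $\|v\|_{H^1}\le1/(1+t)$,
\[
\frac d{dt}\|v\|_{H^1}\le\left(2+\frac C{1+t}\right)\|v\|_{H^1},\qquad
\|v\|_{H^1}\le C\delta(1+t)^C\e^{2t}.
\]
For $t\le(1-\eta)T_\delta$ the last bound is at most $C\delta^\eta(1+T_\delta)^C$, which is $o(1/(1+T_\delta))$. A continuity argument completes the proof.

For (ii) and (iii) we note a consequence of \eqref{Peregrine}. Each $P\in\mathcal P$ tends to a constant $P_\infty$ of modulus one as $|x|\to\infty$, and
\begin{equation}\label{L1}
\|P-P_\infty\|_{L^1}=2\pi,\qquad\|P-P_\infty\|_{L^\infty}\le4 .
\end{equation}

(ii) Take any $\delta_n\to0$, $t_n\ge(1+\eta)T_{\delta_n}$ and $P_n\in\mathcal P$. Let $\xi=4\sqrt2$. For the rays $x=\pm\xi t$, Proposition~\ref{key} puts no restriction on $\delta_n$. Fix
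\[
\lambda=\ri\kappa,\quad 0<\kappa<1,\qquad k=\sqrt{1-\kappa^2},\qquad z=k-\ri\kappa,
\]
such that $\mathcal B(z)\ne0$ for $\delta=0$. By Proposition~\ref{rigid}, this excludes only finitely many $\kappa$.

On the connected set $\{\re\lambda\ge0,\ \im\lambda>0\}\setminus\{\ri\}$, the branch of $k$ asymptotic to $\lambda$ takes values in the closed first quadrant, and $0<\arg(2\lambda+\xi)<\pi/2$. So $\im(k(2\lambda+\xi))>0$ there. For the ray $x=\xi t$ it follows that $\ri\kappa\in D_+$, with $k_+=k$ and $h=2k\kappa$. By reflection, for the ray $x=-\xi t$ we have $\ri\kappa\in D_-$, with $k_-=-k$ and the same $h$.

Let $\Psi_+$ and $\Psi_-$ solve \eqref{zs} with initial values $\psi_+(\cdot,z)$ and $\psi_-(\cdot,\hat z)$. By \eqref{decay},
\[
|\Psi_\pm(\pm\xi t_n,t_n)|\le\e^{-2k\kappa t_n+o(t_n)} .
\]
Their Wronskian is independent of $x$ and $t$, and by \eqref{wr} its modulus is at least $c\,\delta_n$ for large $n$, with $c>0$. Let $Y_n$ be the transfer matrix in $x$ from $-\xi t_n$ to $\xi t_n$ at time $t_n$. Evaluating the Wronskian at $(\xi t_n,t_n)$ gives
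\begin{equation}\label{lower}
c\,\delta_n\le\e^{-4k\kappa t_n+o(t_n)}\,\|Y_n\| .
\end{equation}

For a constant potential of modulus one, $X$ has the imaginary eigenvalues $\mp\ri k$. Up to a diagonal unitary factor, its matrix of eigenvectors is $(e_-,e_+)$. This matrix has singular values $\sqrt{2\pm2\kappa}$, and hence condition number $Q=\sqrt{(1+\kappa)/(1-\kappa)}$. Gronwall's inequality in this basis, together with \eqref{L1}, gives
\[
\|Y_n\|\le Q\exp\left(Q\left(2\xi t_n\|u^{\delta_n}(\cdot,t_n)-P_n\|_{L^\infty}+2\pi\right)\right).
\]
We combine this with \eqref{lower} and with $\log(1/\delta_n)\le2t_n/(1+\eta)$ to obtain
\[
\liminf_{n\to\infty}\|u^{\delta_n}(\cdot,t_n)-P_n\|_{L^\infty}\ge\frac1{8\sqrt2\,Q}\left(4k\kappa-\frac2{1+\eta}\right).
\]
Let $\kappa\to1/\sqrt2$, so that $4k\kappa\to2$ and $Q\to1+\sqrt2$. The right side tends to $\eta/((8+4\sqrt2)(1+\eta))$, and $8+4\sqrt2<14$.

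(iii) Fix $\xi>0$ and let $I_t=[-\xi t,\xi t]$. By \eqref{L1} and \eqref{law}, uniformly in $P\in\mathcal P$,
\begin{align*}
\|u^\delta-P\|_{L^2(I_t)}&\ge\|P\|_{L^2(I_t)}-\|u^\delta\|_{L^2(I_t)}\\
&=\sqrt{2\xi t}\left(1-\sqrt{F(\xi)/\xi}+o(1)\right).
\end{align*}
By Lemma~\ref{small}, $F(\xi)/\xi\to0$ as $\xi\downarrow0$. One fixed small $\xi$ gives the $L^2$ bound. Dividing by $\sqrt{2\xi t}$, and letting $t\to\infty$ and then $\xi\downarrow0$, gives the bound on $d_\delta$.
\end{proof}

\section{Comparison with Earlier Results}
\label{comp}

The exponent $4k\kappa$ in \eqref{lower} is the growth rate of the squared eigenfunctions in \cite{CSS}, and $\kappa=1/\sqrt2$ corresponds to their most unstable mode. Parts (i) and (ii) of Theorem~\ref{thmP} show that this mode sets the lifetime of the Peregrine breather in the full equation. No localized $w$, however carefully chosen, lengthens that lifetime to leading order. This is consistent with the simulations in \cite{CSS}, in which every type of perturbation tested grew to order one.

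For perturbations of the Stokes wave that meet their spectral hypotheses, the theorems of \cite{BM,BLM} say more than Theorem~\ref{thmF}, since they resolve individual oscillations and give an error term. Our limit is a weak one, and we prove no rate of convergence. On the other hand, it covers all breathers and requires no information about the spectrum of the perturbed potential.

The decay assumption in Theorem~\ref{thmF} cannot be relaxed to any fixed exponential rate. The Kuznetsov-Ma breather with $\nu=\ri\kappa$, $\kappa>1$, differs from a Stokes wave by $O(\e^{-2\sqrt{\kappa^2-1}\,|x|})$, uniformly in time. This rate is as large as we wish, yet the breather satisfies \eqref{law} with $F(\xi)$ replaced by $\xi$.

In conclusion, every nonzero localized perturbation drives the solution permanently away from the Peregrine family, and a small one does so at the time \eqref{Tdelta} predicted by the linear theory. The perturbation also destroys the background near the site of the rogue wave, and redistributes the mass according to the universal profile \eqref{F}.

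\begin{thebibliography}{99}

\bibitem{Peregrine} D.H. Peregrine, Water waves, nonlinear Schr\"odinger equations and their solutions, J. Austral. Math. Soc. Ser. B 25 (1983) 16--43.

\bibitem{ZS} V.E. Zakharov, A.B. Shabat, Exact theory of two-dimensional self-focusing and one-dimensional self-modulation of waves in nonlinear media, Sov. Phys. JETP 34 (1972) 62--69.

\bibitem{CSS} A. Calini, C.M. Schober, M. Strawn, Linear instability of the Peregrine breather: numerical and analytical investigations, arXiv:1803.06584.

\bibitem{KH} C. Klein, M. Haragus, Numerical study of the stability of the Peregrine breather, arXiv:1507.06766.

\bibitem{BiM} D. Bilman, P.D. Miller, A robust inverse scattering transform for the focusing nonlinear Schr\"odinger equation, Comm. Pure Appl. Math. 72 (2019); arXiv:1710.06568.

\bibitem{GS} P.G. Grinevich, P.M. Santini, The linear and nonlinear instability of the Akhmediev breather, arXiv:2011.11402.

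\bibitem{HP} M. Haragus, D.E. Pelinovsky, Linear instability of breathers for the focusing nonlinear Schr\"odinger equation, arXiv:2112.14426.

\bibitem{Munoz} C. Mu\~noz, Instability in nonlinear Schr\"odinger breathers, arXiv:1608.08169.

\bibitem{AFM} M.A. Alejo, L. Fanelli, C. Mu\~noz, Review on the stability of the Peregrine and related breathers, arXiv:2008.11590.

\bibitem{KPR} M. Klaus, D.E. Pelinovsky, V.M. Rothos, Evans function for Lax operators with algebraically decaying potentials, J. Nonlinear Sci. 16 (2006) 1--44.

\bibitem{GK} J. Garnier, K. Kalimeris, Inverse scattering perturbation theory for the nonlinear Schr\"odinger equation with non-vanishing background, J. Phys. A 45 (2012) 035202.

\bibitem{JLL} J. Jin, S. Liao, Z. Lin, Nonlinear modulational instability of dispersive PDE models, arXiv:1704.08618.

\bibitem{EGKK} G.A. El, A.V. Gurevich, V.V. Khodorovskii, A.L. Krylov, Modulational instability and formation of a nonlinear oscillatory structure in a ``focusing'' medium, Phys. Lett. A 177 (1993) 357--361.

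\bibitem{Kam} A.M. Kamchatnov, Nonlinear Periodic Waves and Their Modulations, World Scientific, 2000.

\bibitem{BM} G. Biondini, D. Mantzavinos, Long-time asymptotics for the focusing nonlinear Schr\"odinger equation with nonzero boundary conditions at infinity and asymptotic stage of modulational instability, Comm. Pure Appl. Math. 70 (2017); arXiv:1512.06095.

\bibitem{BLM} G. Biondini, S. Li, D. Mantzavinos, Long-time asymptotics for the focusing nonlinear Schr\"odinger equation with nonzero boundary conditions in the presence of a discrete spectrum, arXiv:1907.09432.

\bibitem{ZGW} H. Zhang, X. Geng, K. Wang, Tritronqu\'ee Painlev\'e II asymptotics for the focusing nonlinear Schr\"odinger equation with nonzero boundary conditions, arXiv:2606.29156.

\bibitem{LL} P.D. Lax, C.D. Levermore, The small dispersion limit of the Korteweg-de Vries equation I, Comm. Pure Appl. Math. 36 (1983) 253--290.

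\bibitem{SZ} D.H. Sattinger, V.D. Zurkowski, Gauge theory of B\"acklund transformations II, Physica D 26 (1987) 225--250.

\bibitem{Ransford} T. Ransford, Potential Theory in the Complex Plane, Cambridge University Press, 1995.

\bibitem{Ath} A.G. Athanassoulis, Global well-posedness for the focusing Gross-Pitaevskii equation in the one-dimensional Zhidkov space, arXiv:2611.34274.

\bibitem{KWXZ} S. Kotani, Y. Wang, J. Xu, S. Zhang, Global flows for the cubic nonlinear Schr\"odinger equation without decay assumptions, arXiv:2609.23324.

\end{thebibliography}

\end{document}
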